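\documentclass[11pt]{article}
\usepackage[width=150mm,top=30mm,bottom=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Wr}{Wr}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
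\newcommand{\Q}{\mathcal Q}
\newcommand{\U}{\mathcal U}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfv}{\mathsf v}
\newcommand{\sfF}{\mathsf F}

\title{Separation of variables and the spectrum of\\ quantum Hitchin systems with marked points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hitchin systems with marked points include the rational and elliptic Gaudin models. We solve their quantum spectral problem for the groups $GL_n$ and $PGL_n$, on a compact Riemann surface of any genus, with non-resonant unitary principal series representations at the marked points.

We construct a unitary separation of variables, which identifies the Hilbert space with that of finitely many fermions on the surface. In the separated variables the joint eigenfunctions are Slater determinants, one for each oper with real monodromy. As a consequence, we obtain the tamely ramified analytic Langlands correspondence of Etingof, Frenkel and Kazhdan for $PGL_n$ over $\CC$: the Hecke operators are compact, their joint spectrum is simple, and every real oper occurs. Two cases on the sphere with a single degree of freedom are excluded. The proof does not use the geometric Langlands correspondence.
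\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Finding commuting Hamiltonians is only the first step in solving a quantum integrable model. One must also decide on which Hilbert space they act, determine which joint eigenvalues occur, and write down the eigenfunctions. This paper carries out these steps for Hitchin systems \cite{Hit} of type A with marked points.

This class contains many familiar models, among them the rational and elliptic Gaudin models and the elliptic spin Calogero--Moser model. A variational description of the whole class by Lagrangian one-forms was obtained in \cite{CHSV,Sin}. The thesis \cite{Sin} closes by asking how these systems should be quantised, and what their quantisation has to do with the Langlands correspondence. We take up this question in the operator formalism, where two lines of work meet.

\subsection{The spectral problem in the Langlands framework}

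Beilinson and Drinfel'd \cite{BD} quantised the Hitchin Hamiltonians and identified their possible joint eigenvalues with differential operators on the surface, called \emph{opers}. Teschner \cite{Tes} proposed, for $SL_2$, that the eigenvalues which actually occur are the opers with \emph{real monodromy}.

Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2,EFK4} developed this proposal into the \emph{analytic Langlands correspondence}, for any group and any set of marked points. They introduced integral Hecke operators on the Hilbert space of half-densities on the moduli space of parabolic bundles. They conjectured that these operators are compact, that their common kernel is zero, and that their joint spectrum is labelled by all real opers.

For $PGL_2$ on the sphere, they proved in \cite{EFK3} that the Hecke operators are compact and that the spectrum consists of real opers. They showed that all real opers occur when there are four or five marked points. More recently, Kazhdan and Polishchuk \cite{KP} proved a square-integrability conjecture of \cite{BK} for $PGL_2$ on the projective line over non-archimedean fields, and Dimakis and Wentworth \cite{DW} proved that real $SL_n$-opers form a discrete set.

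\subsection{The spectral problem in separated variables}

An older approach is Sklyanin's \emph{separation of variables} \cite{Skl}. Frenkel \cite{Fre} recognised in it Drinfel'd's construction of automorphic sheaves for $GL_2$ \cite{Dri}. It has been applied to the analytic correspondence in rank two in \cite{Tes,AT}.

In higher rank and genus, classical separated variables were described in \cite{GNR}. Commuting operators in these variables were written as ratios of determinants in \cite{ER,BT}, in the spirit of multiparameter spectral theory \cite{Atk}. These constructions are algebraic. To use them in the spectral problem, one needs a \emph{unitary} transformation to the separated variables, together with its effect on the Hecke operators. This is what we provide.

\subsection{Main results}\label{sec:main}

Fix $n\ge2$, a compact Riemann surface $C$ of genus $g$, and a set $S=\{\sfp_1,\dots,\sfp_N\}$ of $N\ge1$ marked points. The number of degrees of freedom is
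\begin{equation}
m=1+n^2(g-1)+\tfrac12Nn(n-1),
\end{equation}
and we assume that $m\ge2$. This excludes only the sphere with $N\le2$ or with $(N,n)=(3,2)$, $(3,3)$, $(4,2)$. At each marked point we fix complex numbers $\mu_{\alpha a}$, $0\le a<n$, such that
\begin{equation}\label{eq:mu}
2\operatorname{Re}\mu_{\alpha a}\in\ZZ,\qquad \sum_a\mu_{\alpha a}=0,\qquad \mu_{\alpha a}-\mu_{\alpha b}\notin\ZZ\setminus\{0\}.
\end{equation}
They label unitary principal series representations of $PGL_n(\CC)$. All spherical ones are allowed, and $\mu=0$ is the setting of \cite{EFK1,EFK2}.

Let $\Bun^e$ be the stack of rank $n$ bundles of Euler characteristic $e$ with a full flag at each marked point, with scalar automorphisms factored out. The graded pieces of the flags are line bundles $\ell_{\alpha a}$ on it. Let $\HH^e$ be the space of square-integrable half-densities with values in the unitary line bundle
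\[
\ell^{-\mu}\bar\ell^{\,\bar\mu}=\bigotimes_{\alpha,a}\ell_{\alpha a}^{-\mu_{\alpha a}}\,\bar\ell_{\alpha a}^{\,\bar\mu_{\alpha a}}.
\]
We identify $\HH^{e+n}$ with $\HH^e$ by tensoring with $\OO(x_0)$, for a fixed $x_0\notin S$, and put $\HH=\bigoplus_{e\in\ZZ/n}\HH^e$. The Jacobian $\Jac(C)$ acts on $\HH$. For $x\notin S$, the Hecke operator $H_x$ integrates over elementary modifications at $x$. It maps $\HH^{e+1}$ to $\HH^e$ and depends on $x$ as a section of $|K_C|^{1-n}$. Here $|\cdot|$ is the usual absolute value, so that $|K|^2$ is the bundle of densities.

An \emph{oper} is a differential operator
\[
L=\partial^n-L_1\partial^{n-1}+\dots+(-1)^nL_n:\ K_C^{(1-n)/2}\longrightarrow K_C^{(1+n)/2}
\]
which is holomorphic away from $S$ and Fuchsian at $\sfp_\alpha$, with exponents $\frac{n-1}2+\mu_{\alpha a}$. It is \emph{real} if its monodromy representation is isomorphic to its complex conjugate. Opers form an affine space over the space $\Q_0$ of operators $\sum_{k=1}^nf_k\partial^{n-k}$ in which $f_k$ has poles of order less than $k$ on $S$. Let $q_1,\dots,q_m$ be a basis of $\Q_0$.

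For a real oper $L$ there is a non-zero single-valued section $\Phi_L$ of $|K_C|^{1-n}$ on $C\setminus S$, unique up to a scalar, with
\[
L\Phi_L=0,\qquad L^t\,\overline{\Phi_L}=0
\]
(Lemma \ref{lem:real}). We write $\Wr\Phi=\det(\partial^i\bar\partial^j\Phi)_{0\le i,j<n}$, and we introduce the one-particle Hilbert space $\mathfrak h=L^2\big(C,K_C^n|K_C|^{1-n}\big)$.

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item[(i)] The operators $H_x$ are bounded, normal and commuting, with zero common kernel. They are compact on each isotypic component of $\Jac(C)$.
\item[(ii)] Their joint spectrum on $\HH$ is simple. The joint eigenvalues are exactly the sections $\Phi_L$, where $L$ runs over all real opers and $\Phi_L$ over the $n$ normalisations with $\Wr\Phi_L(x_0)=c_n$. Here $c_n\ne0$ is a universal constant. On the corresponding eigenvector $\Psi$, the quantum Hitchin Hamiltonians have eigenvalues $L_k(x)$.
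\item[(iii)] There is a unitary operator $\U:\HH^1\to\bigwedge^m\mathfrak h$, built from $n-1$ fibrewise Fourier transforms, which takes the component of $\Psi$ in $\HH^1$ to a non-zero multiple of
\begin{equation}\label{eq:slater}
\Sigma_L(x_1,\dots,x_m)=\det\big[(q_j\Phi_L)(x_i)\big]_{1\le i,j\le m}.
\end{equation}
The determinants $\Sigma_L$ form an orthogonal basis of $\bigwedge^m\mathfrak h$.
\end{enumerate}
\end{theorem}

The Hilbert space for $PGL_n$ is the subspace of $\Jac(C)$-invariants in $\HH$.

\begin{corollary}\label{cor:pgl}
For $PGL_n$, the operators $H_x$ are compact, normal and commuting, with zero common kernel and simple joint spectrum. On each component of the moduli space, the quantum Hitchin Hamiltonians have an orthonormal eigenbasis with exactly one vector for each real oper with $L_1=0$, that is, for each real $SL_n$-oper.
\end{corollary}

\subsection{Structure of the paper}

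\begin{itemize}
\item Section \ref{sec:setup} describes the geometric setup.
\item Section \ref{sec:sov} constructs $\U$ and proves the central identity, Theorem \ref{thm:wedge}, which expresses the Hecke operators in separated variables.
\item Section \ref{sec:hecke} shows that the spectrum is discrete and relates the Hecke operators to the Hamiltonians.
\item Section \ref{sec:spectrum} determines the spectrum.
\item Section \ref{sec:examples} specialises to genus zero and one, and Section \ref{sec:open} lists open questions.
\end{itemize}

\section{Geometric setup}\label{sec:setup}

We first collect some facts about parabolic bundles. We then fix our conventions for integration on stacks, and introduce the space of differential operators that governs the separation of variables.

\subsection{Parabolic bundles}

We work with coherent sheaves on the orbifold obtained from $C$ by giving each marked point the isotropy group $\ZZ/n$. Let $\omega$ be its canonical bundle and put $\kappa=2g-2+N$. Then $\deg\omega=\kappa-N/n=2(m-1)/n^2>0$, and Riemann--Roch gives
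\begin{equation}\label{eq:h0}
h^0(\omega^j)=0\quad(j<0),\qquad\sum_{j=1}^nh^0(\omega^j)=m.
\end{equation}
The derived fibre of a sheaf $F$ at $\sfp_\alpha$ splits according to the characters $a$ of $\ZZ/n$. Let $\nu_{\alpha a}(F)$ be the Euler characteristic of the $a$th summand and $\ell_{\alpha a}(F)$ its determinant. The objects of $\Bun^e$ are the orbifold bundles with $\chi=e$ and all $\nu_{\alpha a}=1$. The \emph{class} of a sheaf consists of its rank, its Euler characteristic and the numbers $\nu_{\alpha a}$.

Write $\chi(A,B)$ and $\lambda(A,B)$ for the Euler characteristic and the determinant of $R\Hom(A,B)$. By Riemann--Roch,
\begin{align}
\chi(F)&=\deg F+(1-g)\rk F-\sum_{\alpha,a}\frac an\,\nu_{\alpha a}(F),\label{eq:RR}\\
\sigma(A,B):=-\chi(A,B)-\chi(B,A)&=\kappa\rk A\rk B-\sum_{\alpha,a}\nu_{\alpha a}(A)\,\nu_{\alpha a}(B).\label{eq:sigma}
\end{align}
The stack $\Coh$ of sheaves is smooth, with canonical bundle $\lambda(F,F)$.

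\begin{lemma}\label{lem:generic}
The stack of sheaves of a given class is irreducible. If the class contains a bundle with all $\nu_{\alpha a}\le1$, then its generic member is a bundle with only scalar endomorphisms.
\end{lemma}
\begin{proof}
Torsion sheaves of a given class form a connected smooth stack. Indeed, they degenerate to semisimple sheaves, and the sum of the $n$ simple sheaves at $\sfp_\alpha$ deforms to the skyscraper sheaf of an ordinary point. Any bounded family of sheaves of rank $k$ consists of extensions of such torsion sheaves by $\OO(-jx_0)^{\oplus k}$, for large $j$. These extensions form an irreducible stack, which proves the first claim.

Suppose that the generic bundle $F$ has a non-zero non-invertible endomorphism, with kernel $A$ and image $B$. By generic smoothness these subsheaves deform with $F$. Hence the surjections from $\Ext^1(F,F)$ to $\Ext^1(A,F/A)$ and $\Ext^1(B,F/B)$ vanish, and so $\sigma(A,B)\le0$. But \eqref{eq:sigma} gives $\sigma(A,B)=\kappa\rk A\rk B>0$.
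\end{proof}

Call $E\in\Bun^e$ \emph{good} if every quotient $Q$ of rank $0<r<n$ satisfies
\begin{equation}\label{eq:good}
\chi(Q)\ge\frac{re}n-\frac\kappa2\,r(n-r).
\end{equation}
Good bundles form a bounded open substack.

\begin{lemma}\label{lem:split}
If $E$ is not good, then $E=A\oplus Q$ with $A,Q\ne0$ and
\begin{equation}\label{eq:pair}
\Hom(A,Q)=0,\qquad\Ext^1(Q,A)=0.
\end{equation}
In particular, the generic bundle is good.
\end{lemma}
\begin{proof}
Suppose that consecutive Harder--Narasimhan slopes of $E$ differ by at most $\deg\omega$. Then every quotient bundle of rank $r$ has degree at least $\frac rn\deg E-\frac12r(n-r)\deg\omega$. At each marked point, its contribution to the sum in \eqref{eq:RR} exceeds $\frac rn$ times that of $E$ by at most $r(n-r)/2n$. This gives \eqref{eq:good}. If instead there is a larger gap, Serre duality gives \eqref{eq:pair} for that step of the filtration, which therefore splits.
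\end{proof}

\subsection{Test sections and Hecke operators}\label{sec:test}

A \emph{chart} of a smooth stack $\mathcal X$ is a smooth morphism $\pi:Y\to\mathcal X$ from a variety. We write $K_\pi$ for its relative canonical bundle. Over a bounded open substack of $\Bun^e$, bundles with a level structure of high order at one point form a chart with irreducible fibres. We call it a \emph{level chart}.

Following \cite{BK}, a \emph{test section} of a smooth line bundle $\LL$ on $\mathcal X$ is a compactly supported section $\phi$ of $\pi^*\LL\otimes|K_\pi|^2$ on some chart. It is smooth unless we say otherwise. A \emph{distribution} is a compatible family of continuous functionals on the test sections of all charts. When $\mathcal X$ has a dense open subvariety, integration along the fibres of $\pi$ gives a section $\pi_!\phi$ of $\LL$ there, provided that the integrals converge.

We will often use the following \emph{contracting charts}, which go back to \cite{DG}. Let $A,Q$ be sheaves satisfying \eqref{eq:pair}, and let them vary in small charts. The vector bundle $T$ with fibre $\Ext^1(A,Q)$ parametrises extensions $0\to Q\to F\to A\to0$. It is a chart of $\Coh$, by \eqref{eq:pair}. Rescaling $Q$ by $t\in\CC^\times$ rescales the fibres of $T$ and preserves the map to $\Coh$.

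We say that a frame $\eta$ has \emph{weight} $c$ if $|t^*\eta|=|t|^c|\eta|$. Homogeneous frames of $K_T$ and $K_{\Coh}$ have weights $-\chi(A,Q)$ and $\chi(Q,A)-\chi(A,Q)$. Therefore, for any fixed sheaf $B$,
\begin{equation}\label{eq:weights}
K_{\Coh}\otimes K_\pi^2\ \text{ has weight }\ \sigma(A,Q),\qquad\lambda(B,F)^{-1}\ \text{ has weight }\ \chi(B,Q).
\end{equation}

Now fix $x\notin S$. Let $\Hk$ be the stack of inclusions $F\subset F'$ with quotient $\CC_x$, and let $p,p'$ be the projections to $F$ and $F'$. The map $p$ is smooth and $p'$ is projective. Up to powers of the line $K_x=K_C|_x$, we have
\[
K_{\Hk}=p^*K_{\Coh}\otimes\lambda(\CC_x,F),\qquad p'^*K_{\Coh}=p^*K_{\Coh}\otimes\lambda(\CC_x,F)\otimes\lambda(F,\CC_x),
\]
and Serre duality gives
\begin{equation}\label{eq:serre}
\lambda(F,\CC_x)\cong\lambda(\CC_x,F).
\end{equation}
In rank $k$ we obtain
\begin{equation}\label{eq:kernel}
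p'^*K_{\Coh}\cong p^*K_{\Coh}\otimes K_p^2\otimes K_x^{1-k}.
\end{equation}
On $\Bun$ both projections are $\mathbb P^{n-1}$-bundles, and \eqref{eq:kernel} defines the Hecke operator $H_x=p_!p'^*$ of \cite{EFK2}. It takes a test half-density on $Y$ to one on $Y\times_{\Bun}\Hk$. By Fubini's theorem it commutes with $\pi_!$ whenever the integrals converge absolutely.

\subsection{Opers}

Let $z$ be a local coordinate at $\sfp_\alpha$. Let $\mathsf A_\mu$ be the algebra generated by holomorphic functions, by $z\partial$, and by $z^{-1}\prod_a(z\partial-\mu_{\alpha a})$. Its transpose is $\mathsf A_{-\mu}$. We define $\mathscr Q$ as the sheaf of differential operators $K_C^{(1-n)/2}\to K_C^{(1+n)/2}$ which are holomorphic away from $S$ and which near $\sfp_\alpha$ lie in
\[
z^{(1-n)/2}\,\mathsf A_\mu\,z^{(1-n)/2}.
\]
An element of $\mathsf A_\mu$ of order $j$ has leading coefficient divisible by $z^{j-\lfloor j/n\rfloor}$. So the symbols of order $j$ of $\mathscr Q$ are the local sections of $\omega^{n-j}$.

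Put $\Q=H^0(C,\mathscr Q)$. By \eqref{eq:h0}, its elements have order at most $n$. Those of order less than $n$ form $\Q_0$, the monic ones of order $n$ are the opers, and
\begin{equation}\label{eq:dimQ}
\dim\Q_0\le m,\qquad\dim\Q\le\dim\Q_0+1.
\end{equation}
We will see in the next section that both are equalities. The smallness of $\Q$ will allow us to identify operators in the separated variables without computing them.

\section{Separation of variables}\label{sec:sov}

In Section \ref{sec:tower} we recall the chain of Fourier transforms of \cite{Dri,Lau,FGV}, with distributions in place of sheaves. In Section \ref{sec:L2} we show that it is compatible with square-integrability. Sections \ref{sec:diffops} and \ref{sec:wedge} describe its effect on differential operators and on Hecke operators.

\subsection{A chain of Fourier transforms}\label{sec:tower}

Fix $e\in\{1,2\}$, and put $d=m+e-1$ and $\omega_k=\omega^{k-n}$. For $0\le k\le n$, let $\Coh_k$ be the stack of sheaves with the class of $\omega_1\oplus\dots\oplus\omega_k\oplus\CC_x^{\oplus d}$. By \eqref{eq:h0}, the bundles in $\Coh_n$ are those of $\Bun^e$. For $1\le k\le n$, let $\M_k$ be the stack of exact sequences
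\[
0\longrightarrow\omega_k\overset s\longrightarrow F_k\longrightarrow F_{k-1}\longrightarrow0,\qquad F_k\in\Coh_k.
\]
On a chart $T$ of $\Coh_k$, represent $R\Hom(\omega_k,F_k)$ by a map of vector bundles $\sfd:V\to V'$. By Serre duality,
\[
\M_{k+1}|_T=[V^*/V'^*],\qquad\M_k|_T=\{s\in V:\ \sfd s=0,\ s\text{ injective}\}.
\]
The first formula shows that every $\M_k$ is smooth and irreducible. A comparison of dimensions then shows that the equations in the second are transversal. Hence $K_{\M_k}=K_{\Coh_k}\otimes\lambda(\omega_k,F_k)^{-1}$.

For generic $F_k$, $k\ge1$, the map $\sfd$ is surjective with non-zero kernel. Indeed, $\Ext^1(\omega_k,\omega_1\oplus\dots\oplus\omega_k)$ has dimension at most $m$ by \eqref{eq:h0}, and each of $d$ generic elementary modifications lowers this dimension by one until it vanishes.

The line bundles $\vartheta=\det R\Gamma(F_k)^{-1}$ and $\ell_{\alpha a}(F_k)$ change only by fixed lines when $F_k$ is replaced by $F_{k-1}$. On each $\M_k$ we put
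\[
\LL=|K_{\M_k}|\,|\vartheta|^{-1}\,\ell^{-\mu}\bar\ell^{\,\bar\mu}.
\]
On $\M_n$ this is the pullback of $|K_{\Coh_n}|\,\ell^{-\mu}\bar\ell^{\,\bar\mu}$. The bundle $\LL\vartheta$ is a unitary twist of the half-densities on $\M_k$. A distribution has \emph{type} $\epsilon\in\{0,1\}$ if it acts on test sections of $\LL\vartheta^\epsilon$.

The stack $\M_1$ contains, as a dense open subset, the space $\Conf_d$ of reduced divisors $D=\sum x_i$ on $C\setminus S$, with $F_1=\omega_1(D)$. More generally, over the locus where $F_0=\bigoplus\CC_{x_i}$ with distinct $x_i\notin S$, the fibre of $\M_1\to\Coh_0$ has coordinates $v_i$. They are the extension classes, and $\Conf_d$ is the locus where none of them vanishes. Regular frames there are
\begin{equation}\label{eq:frames}
\prod_iv_i\,dx_i\ \text{ for }K_{\M_1},\qquad\prod_iv_i^{-1}dx_i^{\,n}\ \text{ for }\vartheta.
\end{equation}
On $\Conf_d$, sections of $\LL$ are thus symmetric sections of $\boxtimes_i|K_C|^{1-n}$, and sections of $\LL\vartheta$ are antisymmetric sections of $\boxtimes_iK_C^n|K_C|^{1-n}$. In particular,
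\[
L^2(\M_1,\LL\vartheta)=\textstyle\bigwedge^d\mathfrak h.
\]

A distribution $\xi$ on $\M_{k+1}$ gives a distribution on $V^*$. It is homogeneous along the fibres, since scalar automorphisms of $F_k$ rescale them, so it has a fibrewise Fourier transform $\hat\xi$ on $V$. Invariance under $V'^*$ means that $\hat\xi$ is annihilated by the components of $\sfd s$ and their conjugates. Away from the non-injective maps $s$, we can therefore write
\[
\hat\xi=(\sfF\xi)\,\delta(\sfd s)
\]
for a distribution $\sfF\xi$ on $\M_k$. It has the same type as $\xi$, because the Fourier transform preserves half-densities and the other factors of $\LL$ come from the base. The construction is compatible with changes of $T$ and of the resolution $\sfd$.

We need to discard some very unstable sheaves. For $k<n$, let $\Omega_k\subset\Coh_k$ be the open substack where every quotient $Q$ of rank $r\ge1$ satisfies
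\begin{equation}\label{eq:Omega}
\chi(Q)>e-1-\kappa\,r(n-r).
\end{equation}
Let $\M_k^\Omega$ be the preimage of $\Omega_{k-1}$ in $\M_k$. It contains the preimage of $\Omega_k$ if $k<n$. By \eqref{eq:good}, $\M_n^\Omega$ contains all points for which $F_n$ is a good bundle.

\begin{definition}
A \emph{tower} is a sequence $\xi=(\xi_1,\dots,\xi_n)$ of distributions of the same type, with $\xi_k$ defined on $\M_k^\Omega$, such that $\sfF\xi_{k+1}=\xi_k$ over $\Omega_k$.
\end{definition}

The next lemma controls the non-injective maps, which $\sfF$ ignores.

\begin{lemma}\label{lem:contract}
Let $1\le k<n$, let $F_k\in\Omega_k$, and let $s:\omega_k\to F_k$ be non-injective. One can choose $T$ and $V$, with a $\CC^\times$-action fixing $(F_k,s)$, so that the following hold.
\begin{enumerate}
\item[(a)] The total space of $V$ is a vector bundle over the fixed locus, and the action rescales its fibres.
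\item[(b)] At a non-fixed point of $\{\sfd s=0\}$, either the map is injective or the torsion has smaller degree than that of $F_k$.
\item[(c)] Every $\hat\xi$ is invariant, and the line bundle of its test sections has a frame of weight $c>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $F_k=\tau\oplus Q$, with $\tau$ torsion and $Q$ a bundle. Then $s$ takes values in $\tau$, and $(\tau,Q)$ satisfies \eqref{eq:pair}. Take the contracting chart $T$ and $V=V_Q\oplus\Hom(\omega_k,\tau)$. The group rescales the extension class and $V_Q$, which gives (a). A non-split extension has smaller torsion, and a non-zero map $\omega_k\to Q$ is injective, which gives (b).

The action preserves the map to $\M_{k+1}$ from the dual chart, so $\hat\xi$ is invariant. By \eqref{eq:weights},
\[
c=\sigma(\tau,Q)+\chi(\omega_k,Q)-(1-\epsilon)\chi(Q).
\]
Serre duality gives $\chi(\omega_{j-1},Q)-\chi(\omega_j,Q)=\sigma(\omega_j,Q)$. Summing over $k<j\le n$ and using \eqref{eq:sigma}, we find
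\begin{align*}
c&=\sigma(\tau\oplus\omega_{k+1}\oplus\dots\oplus\omega_n,Q)+\epsilon\chi(Q)\\
&=\kappa\,k(n-k)+\sum_{\alpha,a}\nu_{\alpha a}(Q)\big(\nu_{\alpha a}(Q)-1\big)+\epsilon\chi(Q).
\end{align*}
This is positive by \eqref{eq:Omega}.
\end{proof}

We say that a tower is \emph{supported over $\Conf_d$} if, on the support of $\xi_1$, the sheaf $F_0$ is supported at $d$ distinct points of $C\setminus S$.

\begin{proposition}\label{prop:unique}
A tower of type $0$ supported over $\Conf_d$ is determined by the restriction of $\xi_1$ to $\Conf_d$.
\end{proposition}
\begin{proof}
Consider an invariant distribution supported on the fixed locus of a rescaling action of positive weight. It vanishes, since $t^*\phi\to0$ locally with all derivatives as $t\to0$.

Now suppose that $\xi_1$ vanishes on $\Conf_d$. By \eqref{eq:frames}, $\LL$ has weight $2$ under the rescaling of each $v_i$, so $\xi_1=0$. If $\xi_k=0$, then $\hat\xi_{k+1}$ is supported on non-injective maps. Were its support non-empty, we could apply Lemma \ref{lem:contract} at a point of the support with torsion of least degree. The support would lie in the fixed locus, which is a contradiction.
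\end{proof}

\subsection{Square-integrable sections}\label{sec:L2}

Over a dense open part of $\Coh_k$, and up to null sets, $\M_k$ and $\M_{k+1}$ are the projectivisations of the dual bundles $\ker\sfd$ and $(\ker\sfd)^*$. Here we use Lemma \ref{lem:generic}. Square-integrable sections of type $1$ are half-densities on these bundles which transform under rescaling by a unitary character. On such half-densities the Fourier transform is unitary for the $L^2$ norm on the projectivisation: by Bochner's formula it multiplies each spherical harmonic by a phase.

A square-integrable section $f=f_1$ of type $1$ on $\Conf_d$ therefore gives square-integrable sections $f_2,\dots,f_n$, and $f\mapsto f_k$ is unitary. So far these sections are only defined almost everywhere.

\begin{proposition}\label{prop:L2}
Every square-integrable half-density on $\M_k$ is locally integrable on the charts of $\M_k^\Omega$. The sequence $\xi_f=(f_1,\dots,f_n)$ is a tower.
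\end{proposition}
\begin{proof}
The first statement is equivalent to $\pi_!\phi\in L^2$ for all non-negative test half-densities $\phi$. We prove it by induction on $k$.

Locally on the symmetric power of $C$, the stack $\M_1$ is open in a product of quotients $[R/\mathbf G]$. Here $R$ is the space of representations of a cyclic quiver, with equal dimensions at all vertices and a covector at the vertex $0$, and $\mathbf G$ is the group of base changes. The quiver has $n$ vertices at a marked point and one vertex elsewhere. For the Gaussian half-density $\gamma$ on $R$,
\[
\|\pi_!\gamma\|^2=\int_{\mathbf G}\langle h\gamma,\gamma\rangle\,dh.
\]
Let $y^a_i$ be the logarithms of the singular values of $h$ at the vertex $a$. A coordinate on $R$ rescaled by $\exp y$ contributes $1/\cosh y$ to the integrand. By the Cartan decomposition, the integral is at most a constant times $\int\exp(-\mathcal E(y))\,dy$, where
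\begin{align*}
\mathcal E(y)&=\sum_i|y_i^0|+\sum_{a,i,j}\big(|y^a_i-y^{a+1}_j|-|y^a_i-y^a_j|\big)\\
&=\sum_i|y^0_i|+\sum_a\int_{\mathbb R}\big(N_a(t)-N_{a+1}(t)\big)^2dt
\end{align*}
and $N_a(t)=\#\{i:y^a_i\le t\}$. The function $\mathcal E$ is homogeneous of degree one and positive for $y\ne0$. So the integral converges, which settles $k=1$. This is the estimate behind the monopole criterion of \cite{GW}.

Assume the statement for $k$, and let $T$ be a chart of $\Omega_k$. Consider the measure $|f_k|\,\delta(\sfd s)$ on $V$, extended by zero to the non-injective maps. It is locally finite away from those maps. We claim that it is locally finite everywhere, and argue by induction on the degree of the torsion. In the chart of Lemma \ref{lem:contract}, over a small neighbourhood of the given fixed point, the shell of radii between $\frac12$ and $1$ has finite mass by (b). By (c), the shell rescaled by $2^{-j}$ has $2^{-jc}$ times this mass. Summing over $j$ proves the claim.

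Let $\phi=\varphi\gamma$, where $\varphi\ge0$ has compact support on $T$ and $\gamma$ is a Gaussian on the fibres of $V$. By the claim and homogeneity, $\phi$ is integrable against $|f_k|\,\delta(\sfd s)$ for every $f_k$. Hence $\pi_!(\phi\,\delta(\sfd s))\in L^2$. If $\varphi$ is supported over the generic part of $\Coh_k$, unitarity gives
\[
\|\pi_!\hat\phi\|=\|\pi_!(\phi\,\delta(\sfd s))\|.
\]
Since $\hat\phi$ is again a positive Gaussian, monotone convergence extends this equality to all $\varphi$. Such Gaussians dominate every test half-density on $V^*$, which proves the statement for $k+1$.

Finally, multiply $\phi$ by a polynomial in $s$ and $\bar s$. The identity $\int f_{k+1}\hat\phi=\int f_k\,\delta(\sfd s)\,\phi$ holds by definition when $\varphi$ is supported over the generic part. It holds for all $\varphi$ by dominated convergence. These $\phi$ span a dense space of test sections, so $\sfF f_{k+1}=f_k$.
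\end{proof}

Let $\rho$ be the map from $\M_n$ to $\Coh_n$, with scalars factored out, which forgets $s$. Its relative tangent complex is $V/\CC s\to V'$, of rank $e-1$.

For $e=1$, the map $\rho$ is birational, and the determinant of this complex is its Jacobian $\theta\in H^0(\M_n,\vartheta)$. So $\Psi\mapsto\theta\rho^*\Psi$ is unitary.

\begin{definition}
The \emph{separation of variables} is the unitary operator $\U:\HH^1\to\bigwedge^m\mathfrak h$ defined by
\[
\int_{\Conf_m}f\;\U\Psi=\int_{\M_n}f_n\,\theta\,\rho^*\Psi.
\]
\end{definition}

The map $\rho$ is projective over $\Bun^e$, so it pulls test sections back to test sections. Proposition \ref{prop:L2} therefore has the following consequence.

\begin{corollary}\label{cor:L2}
If $\phi$ is a bounded test half-density on the good part of $\Bun^1$, then $\pi_!|\phi|$ is square-integrable.
\end{corollary}

\subsection{Differential operators in separated variables}\label{sec:diffops}

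For $e=2$, the maximal minors of $V/\CC s\to V'$ give a non-zero vector field $\sfv$ along the fibres of $\rho$, with values in $\vartheta$. It maps test sections of $\LL$ to test sections of $\LL\vartheta$, and
\begin{equation}\label{eq:v}
\sfv\,\rho^*\phi=0.
\end{equation}
We thus have two holomorphic differential operators on $\M_n$ which take distributions of type $1$ to distributions of type $0$. They are $\theta$ for $e=1$ and the transpose $\sfv^t$ for $e=2$.

Any algebraic operator $P_n$ of this kind induces operators $P_k$ on all the stacks $\M_k$, with $\sfF P_{k+1}=P_k\sfF$. Indeed, on the chart $V^*$, the operator $P_{k+1}$ is an invariant class in the sheaf of differential operators modulo the left ideal generated by the vertical vector fields. The Fourier isomorphism of Weyl algebras takes the translations by $V'^*$ to the equations $\sfd s=0$. It takes the remaining vertical fields to those of $\M_k|_T\to\M_k$. The transformed class is annihilated by the transversal equations $\sfd s$, so by Kashiwara's lemma it is a differential operator on $\M_k$.

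It follows that $P=(P_k)$ takes towers of type $1$ to towers of type $0$. Let $\widehat P$ be the restriction of $P_1$ to $\Conf_d$. By \eqref{eq:frames} it is an antisymmetric operator from $\boxtimes_iK_C^{(1-n)/2}$ to $\boxtimes_iK_C^{(1+n)/2}$.

\begin{proposition}\label{prop:radial}
We have $\widehat P\in\bigwedge^d\Q^t$, where $\Q^t$ is the space of transposes of elements of $\Q$.
\end{proposition}
\begin{proof}
The sheaf $(\mathscr Q^t)^{\boxtimes d}$ is an increasing union of vector bundles on $C^d$, with global sections $(\Q^t)^{\otimes d}$. By Hartogs' theorem, it suffices to show that $\widehat P$ lies in this sheaf at generic points of the divisors $x_1=\sfp_\alpha$ and $x_1=x_2$. The other variables are spectators, and we omit them. The operator $P_1$ acts between the holomorphic factors
\[
(K_{\M_1}\vartheta^{-1})^{1/2}\ell^\mu\longrightarrow(K_{\M_1}\vartheta)^{1/2}\ell^\mu.
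\]
In both cases $\M_1$ is locally a quotient by a reductive group. By averaging, we can represent $P_1$ by an equivariant operator.

\emph{A marked point.} The chart has coordinates $w_0,\dots,w_{n-1}$, the arrows of the cyclic quiver, and the extension class $v$. The group is $(\CC^\times)^n$ and $z=\prod_aw_a$. Since $\omega^n$ is generated by $z^{1-n}dz^n$, regular frames of $K_{\M_1}$ and $\vartheta$ are $v\,dz$ and $v^{-1}z^{1-n}dz^n$. The trivialisation of $\ell_{\alpha a}$ over $\Conf_d$ is $w_a$ times a regular frame.

The section $z^{(n-1)/2}h(z)\,dz^{(1-n)/2}$ therefore has coefficient $v^{-1}h(z)\prod_aw_a^{\mu_{\alpha a}}$. By equivariance, $P_1$ is $v$ times an invariant operator. The invariant operators are generated by functions of $z$ and by $v\partial_v$, $w_a\partial_{w_a}$ and $\prod_a\partial_{w_a}$. The last three act on $h$ as $-1$, $z\partial+\mu_{\alpha a}$ and $z^{-1}\prod_a(z\partial+\mu_{\alpha a})$. Hence $\widehat P\in z^{(1-n)/2}\mathsf A_{-\mu}\,z^{(1-n)/2}$, as required.

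\emph{A diagonal.} The chart consists of a matrix $X\in\mathfrak{gl}_2$ with eigenvalues $x_1,x_2$ and a covector $v$. The group is $GL_2$. Put $\Delta=x_1-x_2$ and $\beta=\det(v,vX)$, and let $\OO^+$ be the ring of symmetric holomorphic functions of $x_1,x_2$. The locus $\beta\ne0$ is a chart of the symmetric square, diagonal included. Regular frames of the source and target of $P_1$ are $\beta\prod dx_i^{(1-n)/2}$ and $\Delta\prod dx_i^{(1+n)/2}$.

For $c\in\CC$, define operators $R_c$ by
\[
P_1(h\beta^c)=(R_ch)\,\beta^{c+1}.
\]
They depend polynomially on $c$, they preserve $\OO^+$, and $\widehat P=\Delta R_{-1}$.

By equivariance $P_1$ is polynomial in $v$, so we can take its Fourier transform in $v$. Let $s$ be the dual variable and $\beta'=\det(s,Xs)$. In an eigenbasis of $X$ we have $\beta=\Delta v_1v_2$ and $\beta'=\Delta s_1s_2$, up to sign. For generic $c$, the formal Fourier transform of $\beta^c$ is therefore a non-zero multiple of $\Delta^{2c+1}\beta'^{-c-1}$. The transformed operator is regular on $\beta'\neq0$, which is again a chart of the symmetric square. Hence $\Delta^{2c+3}R_c\Delta^{-2c-1}$ preserves $\OO^+$ for generic $c$, and then for all $c$.

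Taking $c=-1$, we find that $\widehat P$ maps both $\OO^+$ and $\Delta\OO^+$ to holomorphic functions. Its coefficients are therefore holomorphic.
\end{proof}

\begin{corollary}\label{cor:top}
We have $\dim\Q_0=m$ and $\dim\Q=m+1$. The operator $\widehat{\sfv^t}$ spans $\bigwedge^{m+1}\Q^t$.
\end{corollary}
\begin{proof}
By \eqref{eq:dimQ} it suffices to show that $\widehat{\sfv^t}\ne0$. Otherwise, Proposition \ref{prop:unique} would give $\sfv^tf_n=0$ for every $f\in C_c^\infty(\Conf_{m+1})$. This is impossible, since these $f_n$ are dense in $L^2(\M_n)$.
\end{proof}

\subsection{Hecke operators in separated variables}\label{sec:wedge}

We are now ready to prove the central identity.

\begin{theorem}\label{thm:wedge}
Let $\Psi=\pi_!\phi$, where $\phi$ is a test section on the good part of $\Bun^2$. Then $H_x\Psi\in\HH^1$, and for every $q\in\Q$,
\begin{equation}\label{eq:wedge}
\sum_{i=1}^{m+1}(-1)^i\,q^{(i)}\,\big(\U H_{x_i}\Psi\big)(x_1,\dots,\widehat{x_i},\dots,x_{m+1})=0
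\end{equation}
as a distribution on $\Conf_{m+1}$. Here $q^{(i)}$ is $q$ acting in the variable $x_i$.
\end{theorem}
\begin{proof}
We first extend the Hecke operator to towers. Let $\Hk_k$ be the stack of inclusions $\omega_k\subset F_k\subset F_k'$ with $F_k'/F_k\cong\CC_x$. It has a smooth map $p$ to the stack $\M_k$ for $e=1$, and a projective map $p'$ to the stack $\M_k$ for $e=2$. From \eqref{eq:kernel} we get
\[
p'^*\LL\cong p^*\LL\otimes|K_p|^2\otimes|K_x|^{1-n}.
\]
So $H_x^t=p'_*p^*$ acts on distributions of type $0$. It respects their domains: if $F'$ satisfies \eqref{eq:Omega} with $e=2$, then $F$ satisfies it with $e=1$.

The operator $H^t_x$ commutes with $\sfF$. To see this, write $H_x^t$ on $\M_{k+1}$ as a composition of three steps:
\begin{itemize}
\item pullback along the smooth base change $\Hk\to\Coh_k$;
\item pullback along the linear map $R\Hom(F_k',\omega_{k+1})[1]\to R\Hom(F_k,\omega_{k+1})[1]$, whose fibre is the line $\Ext^1(\CC_x,\omega_{k+1})$;
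\item pushforward along the projective base change $\Hk\to\Coh_k$.
\end{itemize}
The first and third steps commute with the fibrewise Fourier transform. The second becomes the pushforward along the inclusion $\Hom(\omega_k,F_k)\subset\Hom(\omega_k,F_k')$. The result is $H_x^t$ on $\M_k$.

The identifications of line bundles agree because \eqref{eq:serre} is multiplicative in exact sequences. For $F=\omega_{k+1}$, it is the duality of lines used in the second step. For a torsion sheaf supported away from $x$, it is the identity of the trivial line. The last fact also shows that, on $\Conf_m$, the operator $H_x^t$ is a constant multiple of the pushforward along $D\mapsto D+x$ in the natural frames.

Now let $f$ be a smooth section of type $1$ with compact support in $\Conf_{m+1}$. Write it as an antisymmetric section on $C^{m+1}$, apply $q^t$ in the first variable, and set this variable equal to $x$. This gives a section $f_x$ on $\Conf_m$. The tower
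\[
\xi=\int_{x\in C}H_x^t\,\theta\,\xi_{f_x}
\]
has type $0$ and is supported over $\Conf_{m+1}$. Its restriction to $\Conf_{m+1}$ is a constant multiple of $(q^t\wedge\widehat\theta\,)f$. By Proposition \ref{prop:radial} and Corollary \ref{cor:top}, $q^t\wedge\widehat\theta$ is a multiple of $\widehat{\sfv^t}$. Proposition \ref{prop:unique} then shows that $\xi$ is a multiple of $\sfv^t\xi_f$.

Pair the last term of this tower with $\rho^*\phi$. The result is zero by \eqref{eq:v}. On the other hand, $H_x\rho^*\phi=\rho^*H_x\phi$ is a test section on $\M_n^\Omega$. By Proposition \ref{prop:L2}, $H_x\Psi$ is therefore square-integrable, and the pairing equals
\[
\int_{x\in C}\int_{\Conf_m}f_x\;\U H_x\Psi.
\]
The vanishing of this integral for all $f$ is \eqref{eq:wedge}.
\end{proof}

To use this identity we need a complete set of eigenvectors of the Hecke operators. That is the subject of the next section.

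\section{Hecke operators and Hitchin Hamiltonians}\label{sec:hecke}

In Section \ref{sec:compact} we prove boundedness and compactness. In Section \ref{sec:wronski} we recover the identity operator and the Hamiltonians from Wronskians of Hecke operators.

\subsection{Boundedness and compactness}\label{sec:compact}

For a compact subset $B$ of a chart of $\Bun^e$, let $L^p(B)$ be the space of test sections of $|K_{\Bun}|\,\ell^{-\mu}\bar\ell^{\,\bar\mu}$ of class $L^p$ supported in $B$.

\begin{proposition}\label{prop:reduce}
There is a compact subset $B_0$ of a level chart with the following property. For every $B$ and all sufficiently large $p$, the map $\pi_!:L^p(B)\to\HH^e$ is bounded, and there is a bounded map $\Lambda:L^p(B)\to L^p(B_0)$ with $\pi_!\Lambda=\pi_!$.
\end{proposition}
\begin{proof}
Tensoring with the orbifold line bundle of degree $1/n$ defined by $\sfp_1$ identifies $\Bun^e$ with $\Bun^{e+1}$ and permutes the $\mu_{1a}$. So we may assume that $e=1$.

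Write $B\preceq B'$ if, for all large $p$, there is a bounded map $\Lambda:L^p(B)\to L^p(B')$ with $\pi_!\Lambda=\pi_!$. The maps constructed below preserve positivity when $\mu=0$, so absolute convergence over $B'$ implies absolute convergence over $B$. The relation is transitive, and by partitions of unity it can be checked locally on $B$.

\emph{Change of charts.} Suppose that every bundle parametrised by $B$ occurs in the interior of $B'$. Then $B\preceq B'$. Indeed, we pull $\phi$ back to the fibre product of the two charts, multiply by a compactly supported relative density with fibre integral one, and push forward to $B'$.

\emph{Contraction.} We claim that every point of a chart has a neighbourhood $B$ with $B\preceq B'$, for some $B'$ lying over the good bundles. We use induction on $\dim\End E$, where $E$ is the bundle at this point. If $E$ is not good, use the contracting chart of the splitting in Lemma \ref{lem:split}, with fibre coordinate $u\in\CC^w$. Choose a compactly supported $\eta\ge0$ on $\CC^w\setminus0$ with $\sum_{j\in\ZZ}\eta(2^ju)=1$, and put
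\[
\Lambda\phi=\eta\sum_{j\in\ZZ}(2^{-j})^*\phi.
\]
Then $\pi_!\Lambda\phi=\pi_!\phi$. The terms vanish for $j\ll0$. By \eqref{eq:weights}, the $j$th term has norm $O(2^{-jc+2jw/p})\|\phi\|_p$, with $c=\sigma(A,Q)=\kappa\rk A\rk Q>0$. So $\Lambda$ is bounded for $p>2w/c$. The support of $\Lambda\phi$ lies near a compact set of non-split extensions. These have smaller endomorphism algebras than $E$, which proves the claim.

\emph{Choice of $B_0$.} Good bundles form a bounded family, so they all occur in a family over a projective variety, namely a flag bundle over a Quot scheme. Hence they all occur in the interior of a single compact set $B_1$. By the first two steps, $B\preceq B_1$ for every $B$, and $B_1\preceq B_0$ for some $B_0$ in a level chart $Y$ of the good bundles.

\emph{Boundedness.} The square of $\|\pi_!|\phi|\|$ is the integral of $|\phi(y)||\phi(y')|$ over the generic part of $Y\times_{\Bun}Y$. Resolve the closure of this variety in $Y\times Y$, so that the density of integration is locally the absolute value of a monomial. By Corollary \ref{cor:L2} this density is locally integrable. Being monomial, it is then locally in $L^{1+\varepsilon}$ for some $\varepsilon>0$.

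Pullback along a dominant morphism of smooth varieties maps $L^p$ to $L^{p'}$ on compact sets, with $p'\to\infty$ as $p\to\infty$. This holds because a small negative power of a non-zero Jacobian minor is integrable. H\"older's inequality now bounds $\pi_!$ on $L^p(B_0)$ for large $p$.
\end{proof}

We also need a theorem of Lax \cite{Lax}, whose short proof we include.

\begin{lemma}\label{lem:lax}
Let $\jmath$ be a bounded map with dense range from a Banach space $\mathcal B$ to a Hilbert space. Let $\widetilde T$ be a bounded operator on $\mathcal B$ with $\langle\jmath\widetilde Tu,\jmath u'\rangle=\langle\jmath u,\jmath\widetilde Tu'\rangle$. Then $\jmath\widetilde T=T\jmath$ for an operator $T$ with $\|T\|\le\|\widetilde T\|$. If $\widetilde T$ is compact, so is $T$.
\end{lemma}
\begin{proof}
Repeated use of the Cauchy--Schwarz inequality gives $\|\jmath\widetilde Tu\|^{l}\le\|\jmath\widetilde T^{l}u\|\,\|\jmath u\|^{l-1}$ whenever $l$ is a power of $2$. So $\|T\|$ is at most the spectral radius of $\widetilde T$. If $\widetilde T$ is compact, it has closed invariant subspaces of finite codimension with arbitrarily small spectral radius. We apply the same bound to these subspaces.
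\end{proof}

\begin{proposition}\label{prop:compact}
The operators $H_x$ are bounded, locally uniformly in $x$. They are normal and commute with each other and with $\Jac(C)$. They are compact on each isotypic component of $\Jac(C)$.
\end{proposition}
\begin{proof}
Let $H_x^*$ be defined by the transposed correspondence. Let $T$ be either $H_x^*H_x$ or $\Pi H_x^*H_x$, where $\Pi$ is the projector onto an isotypic component. In both cases $T$ is given by a smooth kernel on a correspondence whose two projections are smooth and proper, with irreducible fibres.

After a change of charts, $T$ acts on test sections by an operator $R:L^p(B_0)\to L^p(B)$, with $B$ in a level chart. This operator is a composition of a pullback along a submersion, multiplication by a smooth compactly supported kernel, and a pushforward along a submersion. So it is bounded for $1\le p\le\infty$. Apply Lemma \ref{lem:lax} with $\jmath=\pi_!$ and $\widetilde T=\Lambda R$. It shows that $H_x$ is bounded, locally uniformly in $x$.

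For $x\ne y$, the operator $H_x$ commutes with $H_y$ and $H_y^*$ by Fubini's theorem. The same holds for $x=y$ by strong continuity. Commutation with $\Jac(C)$ is clear from the definition.

It remains to show that $R$ is compact when $T=\Pi H_x^*H_x$. We use an iteration argument as in \cite{CNSW}. Let $Y$ be the level chart containing $B_0$. The kernel of $(R^*R)^j$ is the pushforward of a smooth compactly supported density along a morphism $Z_j\to Y\times Y$, where $Z_j$ parametrises chains of modifications. Both projections $Z_j\to Y$ are smooth, and their non-empty fibres are irreducible.

Two parabolic bundles with the same determinant are isomorphic away from $x$. So any two points of $\Bun^e$ are joined by a chain of modifications at $x$ and translations by $\Jac(C)$. The pairs joined by a chain of length $j$ form constructible subsets which exhaust $Y\times Y$, so a single $j$ suffices. For this $j$, every non-empty fibre of the first projection dominates the second factor.

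The critical locus of $Z_j\to Y\times Y$ therefore meets each such fibre in a null set. By Dini's theorem and Schur's test, the part of the kernel near the critical locus has arbitrarily small operator norm on $L^2$. The remaining part is smooth. Hence $(R^*R)^j$ and $R$ are compact on $L^2$. By interpolation \cite{Kra}, $R$ is compact on $L^p$ for $1<p<\infty$, and Lemma \ref{lem:lax} applies.
\end{proof}

\subsection{Wronskians of Hecke operators}\label{sec:wronski}

Let $\mathsf t_x$ be the unitary operator $(\mathsf t_x\Psi)(E)=\Psi(E(x))$. We write $\Delta$ for the Vandermonde polynomial in $n$ variables. We write $\mathsf e_k$ both for the elementary symmetric polynomials and for the corresponding invariant polynomials on $\mathfrak{gl}_n$.

\begin{proposition}\label{prop:wronski}
There are holomorphic differential operators $\mathsf a_k(x)$ on $\Bun^e$, with $\mathsf a_0=1$, and a constant $c_n\ne0$, such that
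\begin{equation}\label{eq:wronski}
\mathsf e_k(\partial)\Delta(\partial)\Delta(\bar\partial)\,H_{x_1}\cdots H_{x_n}\Psi\,\big|_{x_i=x}=n!\,c_n\,\mathsf t_x\,\mathsf a_k(x)\Psi
\end{equation}
in the sense of distributions, for all $\Psi\in\HH$. Up to sign, the symbol of $\mathsf a_k(x)$ is $\mathsf e_k$ of the Higgs field at $x$.
\end{proposition}
\begin{proof}
For $\varphi\in C_c^\infty(\mathfrak{gl}_n)$, put
\[
I_\varphi(x_1,\dots,x_n)=\int_{U(n)}\int_{\mathfrak n}\varphi\big(h(\operatorname{diag}(x_i)+u)h^{-1}\big)\,du\,dh,
\]
where $\mathfrak n$ is the space of strictly upper triangular matrices. The Fourier transform of $I_\varphi$ is $I_{\hat\varphi}$, and by the Schur decomposition $\int\hat\varphi$ is proportional to $\int|\Delta|^2I_{\hat\varphi}$. This gives Harish-Chandra's limit formula \cite{HC},
\begin{equation}\label{eq:HC}
\mathsf e_k(\partial)\Delta(\partial)\Delta(\bar\partial)I_\varphi\big|_{x_i=x}=c\,\mathsf e_k(\partial_X)\varphi\big|_{X=x},\qquad c\ne0.
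\end{equation}

Work on a level chart whose level structure lies outside a coordinate disc around $x$. Modifications in this disc act on the chart. By Proposition \ref{prop:reduce}, $\Psi$ is locally integrable on it, so by continuity it suffices to prove \eqref{eq:wronski} for smooth sections.

The value of $H_{x_1}\cdots H_{x_n}\Psi$ at $E$ is an integral over chains $E\subset E_1\subset\dots\subset E_n$. Given a trivialisation of $E$ near $x$, the bundles $E_n=(z-X)^{-1}E$, with $X\in\mathfrak{gl}_n$, form an open set of the possible end points. By the theory of elementary divisors, these open sets cover all $E_n$ with $E_n/E$ supported at $x$. In each of them, $X=x$ is the bundle $E(x)$.

Over such an open set, the chains are the flags preserved by $X$. By \eqref{eq:kernel}, the density of integration is the one in $I_\varphi$ times the absolute value of a nowhere vanishing holomorphic function. This absolute value does not depend on the ordering of the eigenvalues, because Hecke kernels at distinct points commute. So the function depends only on $X$, and we absorb it into the frame of $K_{\Bun}$.

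A partition of unity and \eqref{eq:HC} now give \eqref{eq:wronski}, where $\mathsf a_k(x)$ is $\mathsf e_k(\partial_X)$ in this frame. The construction involves only the germ of $E$ at $x$, so the factor $c_n$ depends neither on $E$ nor on $x$. Finally, the variation $\delta X$ is the deformation $\delta X/(z-x)$. It pairs with a Higgs field by evaluation at $x$, which gives the symbol.
\end{proof}

\begin{remark}
The operators $\mathsf a_k(x)$ are given by a formula which is local at $x$ and independent of the trivialisation. They therefore come from the Feigin--Frenkel centre \cite{FF}, and their symbols show that they generate its image. They are the quantum Hitchin Hamiltonians of \cite{BD,EFK1}.
\end{remark}

If $H_x\Psi=0$ for all $x$, then \eqref{eq:wronski} with $k=0$ gives $\Psi=0$. Together with Proposition \ref{prop:compact}, this proves Theorem \ref{thm:main}(i).

\section{The spectrum}\label{sec:spectrum}

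What remains is analysis on the Riemann surface. We first study real opers directly, and then compare them with the Hecke eigenvalues.

\subsection{Real opers}

The orthogonality argument below is familiar from multiparameter spectral theory \cite{Atk} and from its use for spin chains \cite{CGL}.

\begin{lemma}\label{lem:real}
\leavevmode
\begin{enumerate}
\item[(a)] Let $L,L'$ be opers. Let $\Phi\ne0$ be a section of $|K_C|^{1-n}$ on $C\setminus S$ with $L\Phi=0$ and $L'^t\overline\Phi=0$. Then $\Wr\Phi\ne0$, $L=L'$, the oper $L$ is real, and $\Phi$ is determined by $L$ up to a scalar.
\item[(b)] Every real oper $L$ has such a section $\Phi_L$, and $\Sigma_L$ is a non-zero element of $\bigwedge^m\mathfrak h$.
\item[(c)] If $L\ne L'$ are real opers, then $\Sigma_L\perp\Sigma_{L'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Phi$ be as in (a). Locally $\Phi=\sum_{i=1}^r\varphi_i\overline{\varphi_i'}$, with linearly independent solutions $\varphi_i$ of $L$ and linearly independent solutions $\varphi'_i$ of $L'^t$. Near $\sfp_\alpha$, it is a sum of terms $|z|^{n-1}z^{\mu_{\alpha a}}\bar z^{-\bar\mu_{\alpha b}}$ multiplied by power series and logarithms. Single-valuedness and \eqref{eq:mu} force $\mu_{\alpha a}=\mu_{\alpha b}$. Hence, for all $i,j\ge0$ and $\varepsilon>0$,
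\begin{equation}\label{eq:bound}
(z\partial)^i(\bar z\bar\partial)^j\Phi=O(|z|^{n-1-\varepsilon}).
\end{equation}
In particular $q\Phi=O(|z|^{-\varepsilon})$, so $q\Phi\in\mathfrak h$, for every $q\in\Q_0$.

The determinant $\det(\partial^i\bar\partial^j\Phi)_{0\le i,j<r}$ is a non-zero section of $|K_C|^{r(r-n)}$. Locally it is the product of a holomorphic and an antiholomorphic Wronskian, and by \eqref{eq:bound} it is $O(|z|^{r(n-r)-\varepsilon})$. The logarithm of its absolute value is therefore subharmonic in holomorphic frames of $K_C(S)$, marked points included. This forces $r(r-n)\kappa\ge0$, so $r=n$.

Thus $\Wr\Phi\ne0$, and $q\mapsto q\Phi$ is injective on $\Q_0$. Two non-proportional sections $\Phi$ for the same pair $L,L'$ would have a non-zero linear combination with $r<n$. So $\Phi$ is unique up to a scalar.

Now let $\Phi$ and $\Phi'$ satisfy \eqref{eq:bound}, with $L\Phi=0$ and $L'^t\overline{\Phi'}=0$. For $q\in\Q_0$, integration by parts gives
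\begin{equation}\label{eq:orth}
\big\langle(L'-L)\Phi,\,q\Phi'\big\rangle=\int_C(L'\Phi)\,\bar q\,\overline{\Phi'}=\int_C\Phi\;\bar q\,L'^t\overline{\Phi'}=0.
\end{equation}
The boundary terms on the circles $|z|=\varrho$ are $O(\varrho^{1-\varepsilon})$ by \eqref{eq:bound}, so they do not contribute.

Take $\Phi'=\Phi$ and $q=L'-L$ in \eqref{eq:orth}. We get $(L'-L)\Phi=0$, and so $L=L'$. The local systems of solutions of $L$ and $L^t$ are dual to each other. So the single-valued sections with $L\Phi=0=L^t\overline\Phi$ are the morphisms from the conjugate of the local system of $L$ to that local system. Those with $r=n$ are the isomorphisms. This proves (a) and (b).

Finally, $\langle\Sigma_L,\Sigma_{L'}\rangle$ is proportional to $\det\big[\langle q_i\Phi_L,q_j\Phi_{L'}\rangle\big]$. By \eqref{eq:orth}, the non-zero vector $L'-L\in\Q_0$ annihilates this matrix, which proves (c).
\end{proof}

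\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii) and (iii)]
By part (i), $\HH$ has an orthonormal basis of joint eigenvectors. Let $\Psi=(\Psi_e)$ be any joint eigenvector, with eigenvalue $\Phi\not\equiv0$. Then
\begin{equation}\label{eq:eigen}
H_x\Psi_{e+1}=\Phi(x)\Psi_e.
\end{equation}
So all components $\Psi_e$ are non-zero, and any one of them determines the others. Pairing \eqref{eq:eigen} with a test section shows that $\Phi$ is smooth on $C\setminus S$. By \eqref{eq:wronski},
\begin{equation}\label{eq:norm}
\Wr\Phi(x)\,\Psi=c_n\,\mathsf t_x\Psi.
\end{equation}
Hence $\Wr\Phi$ vanishes nowhere and $\Wr\Phi(x_0)=c_n$. In particular, the sections $q_1\Phi,\dots,q_m\Phi$ are linearly independent.

By boundedness, Theorem \ref{thm:wedge} extends to all of $\HH^2$. Applied to $\Psi_2$, it reads
\[
(q\Phi)\wedge\U\Psi_1=0\qquad\text{for all }q\in\Q.
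\]
A non-zero antisymmetric tensor of degree $m$ has at most $m$ independent linear factors. If it has $m$ of them, it is proportional to their product. So $\U\Psi_1$ is a non-zero multiple of $q_1\Phi\wedge\dots\wedge q_m\Phi$. This shows that $\Phi$ determines $\Psi$ up to a scalar, and the spectrum is simple.

Since $\dim\Q=m+1$, it also shows that $L\Phi=0$ for a unique oper $L$. Cramer's rule and \eqref{eq:wronski} then give $\mathsf a_k(x)\Psi=L_k(x)\Psi$.

The conjugate $\overline\Psi$ is an eigenvector for the parameters $-\mu$, with eigenvalue $\overline\Phi$. By the same argument, $L'^t\overline\Phi=0$ for some oper $L'$. Lemma \ref{lem:real}(a) shows that $L$ is real and that $\Phi$ is a normalisation of $\Phi_L$. The other normalisations occur as well, on the vectors $(\zeta^e\Psi_e)$ with $\zeta^n=1$.

The components $\Psi_1$ of the eigenvectors span a dense subspace of $\HH^1$, and $\U$ is unitary. So the determinants $\Sigma_L$ of the opers which occur span a dense subspace of $\bigwedge^m\mathfrak h$. If a real oper did not occur, then by Lemma \ref{lem:real}(b) and (c) its determinant would be a non-zero vector orthogonal to this subspace. Hence every real oper occurs.
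\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pgl}]
The operators $\mathsf t_x$ generate the action of $\Jac(C)$. By \eqref{eq:norm}, an eigenvector is invariant if and only if $\Wr\Phi_L$ is constant. This function has constant absolute value and satisfies $\partial\log\Wr\Phi_L=L_1$. So it is constant if and only if $L_1=0$. The corollary now follows from Theorem \ref{thm:main}.
\end{proof}

\section{Examples}\label{sec:examples}

We now write out the result for the models whose Lagrangian one-forms were constructed in \cite{CHSV,Sin}.

\subsection{Rational Gaudin model}

Let $C$ be the sphere, with marked points $z_1,\dots,z_{N-1},\infty$, and put $\mathsf P(z)=\prod_{\alpha<N}(z-z_\alpha)$. On the component where the generic bundle is trivial, the Hilbert space consists of $PGL_n(\CC)$-invariant twisted half-densities on the product of $N$ flag varieties, square-integrable on the quotient. The operators $\mathsf a_k(x)$ generate the Hamiltonians of the Gaudin model with principal series representations at its sites.

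In separated variables, the eigenfunctions are
\[
\Sigma_L=\det\left[\frac{x_i^{\,l}}{\mathsf P(x_i)^{k-1}}\,\partial^{n-k}\Phi_L(x_i)\right],
\]
with columns labelled by $2\le k\le n$ and $0\le l\le(k-1)N-2k$. There is one for each Fuchsian operator with the prescribed exponents and real monodromy, and they form an orthogonal basis. For $n=2$ the determinant reduces to Sklyanin's factorised wave function,
\[
\Sigma_L=\prod_{i<j}(x_j-x_i)\,\prod_i\frac{\Phi_L(x_i)}{\mathsf P(x_i)}.
\]

\subsection{Elliptic Gaudin and elliptic spin Calogero--Moser models}

Let $C=\CC/(\ZZ+\tau\ZZ)$. Then $m=1+\frac12Nn(n-1)$, so Theorem \ref{thm:main} applies for all $N\ge1$ and $n\ge2$. The space $\Q_0$ is spanned by the operators $f\,\partial^{n-k}$, where $f$ is an elliptic function with poles of order less than $k$ at the marked points. This solves the elliptic Gaudin model.

The case $N=1$ is the elliptic spin Calogero--Moser model. For $n=2$, with parameters $\pm\mu$ and zero total momentum, its spectrum is the set of $E\in\CC$ for which the Lam\'e operator $\partial^2+(\frac14-\mu^2)\wp(z)-E$ has real monodromy.

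\section{Perspectives and open questions}\label{sec:open}

We have determined the spectrum and the eigenfunctions of quantum Hitchin systems of type A with marked points. We end with three questions that our method leaves open.

\paragraph{Other groups:} The chain of Fourier transforms relies on the mirabolic subgroup of $GL_n$. For other groups with marked points, we do not know a substitute for $\U$ which would show that every real oper occurs.

\paragraph{Irregular singularities:} The periodic Toda chain and the discrete self-trapping model are realised in \cite{Sin} as Gaudin models with double poles. One expects a formula like \eqref{eq:slater} for them, with real Stokes data in place of real monodromy.

\paragraph{Path integrals:} We have not addressed the path integral quantisation of Lagrangian one-forms proposed in \cite{Sin}. Theorem \ref{thm:main} gives the spectral expansion of the multitime propagator, against which such a construction could be tested.

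\end{document}
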